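\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
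\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\kA}{\mathfrak{A}}
\newcommand{\kB}{\mathfrak{B}}
\newcommand{\dett}{\operatorname{det}_{\tau}}
\newcommand{\Sin}{\Sigma^{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An $L^2$-Fried theorem for Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an $L^2$-Ruelle $\zeta$-function for any smooth Anosov flow on a compact manifold and any Galois cover. It is an alternating product of Fuglede--Kadison determinants. Their logarithms are subharmonic on the complex plane, and their Laplacians are the densities of Pollicott--Ruelle resonances on the cover. We prove that the value at zero of this function is the $L^2$-torsion, whenever the determinants do not vanish there. For the universal cover of an orientable three-manifold this condition always holds, and the value is $\exp(\Vol/6\pi)$, where $\Vol$ is the hyperbolic volume. We deduce a corrected form of the equivariant Fried conjecture of Hochs and Saratchandran, for deck transformations with finite conjugacy class.
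\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Fried's conjecture on covering spaces}

Let $\varphi$ be a smooth Anosov flow on a compact manifold $X$, and $\rho$ a finite-dimensional unitary representation of $\pi_1(X)$. For $\Real\sigma$ large, the Ruelle $\zeta$-function is
\begin{equation}\label{eq Ruelle}
R(\sigma)=\exp\sum_{\gamma}\frac{T^{\#}_\gamma}{l_\gamma}e^{-\sigma l_\gamma}\sgn\det(1-P_\gamma)\tr\rho(\gamma).
\end{equation}
The sum runs over closed flow curves $\gamma$, with period $l_\gamma$, primitive period $T^\#_\gamma$ and linearised Poincar\'e map $P_\gamma$. This function continues meromorphically to $\C$ \cite{GLP13,DZ16}. Fried \cite{Fried87} conjectured that $|R(0)|$ is the analytic torsion of $X$ if $\rho$ is acyclic.

Hochs and Saratchandran \cite{HS25a} generalised Guillemin's trace formula to proper, cocompact group actions. In \cite{HS25b} they used this to attach a $\zeta$-function $R^g$ to a group element $g$. They asked when $R^g$ can be continued to zero, and when
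\begin{equation}\label{eq HS}
R^g(0)=T_g^2,
\end{equation}
where $T_g$ is equivariant analytic torsion \cite{HS22}. They also observed that \eqref{eq HS} fails in the most basic noncompact case, that of $g=e$ on a universal cover. There $T_e$ is the $L^2$-torsion of Lott and Mathai \cite{Lott92,Mathai92}, which is often nontrivial. But $R^e$ is the constant $1$ if no closed flow curve is contractible.

\subsection*{An $L^2$-Fried theorem}

We show that this failure is caused by the way in which $R^e$ is continued. On an infinite cover, the resonances of the flow in degree $k$ are no longer discrete. They have a density, a positive measure $\mu_k$ on $\C$, and the support of this measure can separate $0$ from the half-plane where the $\zeta$-function is first defined. Analytic continuation ignores this obstacle. The appropriate continuation of the logarithm of the $k$th dynamical determinant is the \emph{subharmonic} function $\log D_k$ with Laplacian $2\pi\mu_k$.

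We construct $\mu_k$ and $D_k$ in Theorem \ref{thm cont}, and show that they are independent of all choices. Our main result, Theorem \ref{thm Fried}, is the equality
\begin{equation}\label{eq main intro}
\prod_k D_k(0)^{(-1)^{k+1}}=T^{(2)}(X)
\end{equation}
with the $L^2$-torsion. It holds for every smooth Anosov flow, in every dimension and on every Galois cover, provided that the factors on the left are nonzero.

For the universal cover of an orientable three-manifold, no hypothesis is needed. By Theorem \ref{thm volume}, every Anosov flow on such a manifold satisfies
\[
\log D_1(\sigma)=0\quad\text{for $\Real\sigma$ large},\qquad\qquad \log D_1(0)=\frac{\Vol(X)}{6\pi},
\]
where $\Vol(X)$ is the total volume of the hyperbolic pieces of $X$. So the density of resonances of any Anosov flow on a hyperbolic three-manifold determines its volume.

Corollary \ref{cor HS} gives the corresponding form of \eqref{eq HS} for all deck transformations with finite conjugacy class. We do not treat infinite conjugacy classes, or actions that are not free actions of discrete groups.

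\subsection*{Earlier work}

For finite-dimensional $\rho$, Fried's conjecture was proved for hyperbolic and locally symmetric manifolds in \cite{Fried86,Shen18}, and for large classes of three-dimensional flows in \cite{SM96,DGRS20,JZ24}. Deformation invariance was studied in \cite{DGRS20,CD24,BS24}, and a combinatorial analogue is due to Forman \cite{Forman98}. Becker and Lawton \cite{BL26} showed that the conjecture can fail if zero is a resonance. The equality \eqref{eq HS} was proved for some explicit flows in \cite{HS25b}, and for suspensions of isometries in \cite{HP25}. Resolvent bounds for the regular representation occur in Moy's work \cite{Moy26} on random covers. We know of no earlier version of \eqref{eq main intro} for general Anosov flows on infinite covers.

Our proof uses no known case of Fried's conjecture. It has to avoid analytic continuation in the representation, and also approximation of Fuglede--Kadison determinants, which are discontinuous. We therefore show that the flow defines a finite chain complex at $\sigma=0$, and compare it with the cellular complex by \emph{invertible} maps. The measures $\mu_k$ are modelled on Brown's spectral measure \cite{Brown86}. The splitting of a transfer operator into a triangular and a trace-class part is due to Baladi and Tsujii \cite{BT08}. The reduction to cross-sections is in the spirit of \cite{SM96,JZ24}, but we use smooth cutoff functions in place of Markov partitions.

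\section{Preliminaries and results}

Throughout, $X$ is a compact, connected manifold without boundary, of dimension $m+1$. It carries a smooth Anosov flow $\varphi$, generated by a vector field $u$. We write $\pi_1=\pi_1(X)$, and $\tilde X$ for the universal cover. We do not assume transitivity, orientability or the existence of an invariant volume.

\subsection{Determinants and torsion}

Let $\cA$ be a von Neumann algebra with a faithful, normal, finite trace $\tau$, which we extend to matrices. Let $\rho$ be a homomorphism from $\pi_1$ to the unitary group of $\cA$, and $\cE\to X$ the associated flat bundle of right $\cA$-modules. The main example comes from a Galois cover with group $\Gamma$. Then $\cA$ is the group von Neumann algebra $\cN\Gamma$, with its standard trace $\tr_e$.

The Fuglede--Kadison determinant of a square matrix $a$ over $\cA$ is $\dett a=\exp\tau(\log|a|)\in[0,\infty)$. It is zero if $a$ has a kernel. It is multiplicative, for products and for block triangular matrices, and
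\[
\dett(1-ab)=\dett(1-ba),\qquad \dett e^a=e^{\Real\tau(a)}.
\]
If $a(\sigma)$ is holomorphic, then $\log\dett a(\sigma)$ is subharmonic, and it is harmonic where $a(\sigma)$ is invertible. See \cite{FK52,Brown86}.

A finite chain complex $C$ of based, free $\cA$-modules is \emph{det-acyclic} if its Hilbert completion has no reduced homology and is of determinant class. Its torsion $T(C)>0$ is then $\exp(-\rho^{(2)}(C))$, in the notation of \cite{Luck02}. We use the following facts. See Theorem 3.35 in \cite{Luck02}, and \cite{BFK99} for general $\cA$.
\begin{enumerate}
\item[(T1)] A complex with one differential $a\colon\cA^n\to\cA^n$, from degree $k+1$ to degree $k$, is det-acyclic if and only if $\dett a>0$. Its torsion is $(\dett a)^{(-1)^{k+1}}$.
\item[(T2)] If two terms of a based exact sequence $0\to C'\to C\to C''\to0$ are det-acyclic, then so is the third, and $T(C)=T(C')T(C'')$.
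\item[(T3)] If $f\colon C\to C'$ is a homotopy equivalence, then $C$ is det-acyclic if and only if $C'$ is, and $T(C')=T(C)T(\cone f)$. If $f$ is an isomorphism, then $T(\cone f)=\prod_k(\dett f_k)^{(-1)^{k+1}}$.
\end{enumerate}
We call $X$ det-acyclic if its cellular chain complex $C(X;\cE)$ is, and then write $T_\tau(X)=T(C(X;\cE))$. This does not depend on the triangulation \cite{Chapman74}. By the $L^2$-Cheeger--M\"uller theorem \cite{BFKM96}, it equals the analytic $L^2$-torsion.

\subsection{The $L^2$-Ruelle $\zeta$-function}

For $k=0,\dots,m$, let
\[
\cE_k=\textstyle\bigwedge^k(TX/\R u)\otimes|\Lambda|\otimes\cE,
\]
where $|\Lambda|$ is the density bundle. The flow pushes sections of $\cE_k$ forward, using parallel transport in $\cE$. This is the transpose of pulling back $k$-forms that are annihilated by $u$. For $\Real\sigma$ large, the resolvent
\[
\cR(\sigma)=\int_0^\infty e^{-\sigma t}(\varphi_t)_*\,dt
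\]
converges on continuous sections. If $\cA$ is infinite-dimensional, it need not continue meromorphically. We will see that it does continue after a perturbation of finite rank over $\cA$.

\begin{definition}\label{def reg}
A \emph{probe} is a pair of entire families of $\cA$-linear maps
\[
A(\sigma)\colon\cA^n\to\Gamma^\infty(\cE_k),\qquad B(\sigma)\colon\Gamma^0(\cE_k)\to\cA^n,
\]
where $B(\sigma)$ is integration against smooth sections of the dual bundle. Let $U\subset\C$ be convex and open, and suppose it contains all large real numbers. A probe $(A,B)$ is a \emph{regulariser on $U$} if the following hold.
\begin{itemize}
\item[(a)] The matrix $1+B\cR A$ is invertible for large real $\sigma$. We write
\[
E=(1+B\cR A)^{-1},\qquad \cR_{A,B}=\cR-\cR AEB\cR.
\]
\item[(b)] For every probe $(A',B')$, the matrix $B'\cR_{A,B}A'$ extends holomorphically to $U$.
\end{itemize}
\end{definition}

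Here $\cR_{A,B}$ is the resolvent of the generator perturbed by $AB$. The matrix $E=1-B\cR_{A,B}A$ extends holomorphically to $U$ as well.

\begin{theorem}\label{thm cont}
For each $k$ and each $c>0$, there is a regulariser on the half-strip $U_c=\{\Real\sigma>-c,\ |\Imag\sigma|<c\}$. There is a unique function $D_k\colon\C\to[0,\infty)$ with the following two properties.
\begin{itemize}
\item[(a)] For $\Real\sigma$ large,
\begin{equation}\label{eq series}
\log D_k(\sigma)=-\Real\sum_\gamma\frac{T^\#_\gamma}{l_\gamma}e^{-\sigma l_\gamma}\frac{\tr(\bigwedge^kP_\gamma)}{|\det(1-P_\gamma)|}\,\tau(\rho(\gamma)).
\end{equation}
\item[(b)] For every regulariser on a set $U$, we have $D_k=e^h\dett E$ on $U$, for a harmonic function $h$.
\end{itemize}
In particular, $\log D_k$ is subharmonic on $\C$.
\end{theorem}
This theorem is proved in Section \ref{sec constr}.

\begin{definition}
The \emph{density of resonances} in degree $k$ is the positive measure $\mu_k=\frac1{2\pi}\Delta\log D_k$. The \emph{$L^2$-Ruelle $\zeta$-function} is
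\[
R_\tau(\sigma)=\prod_{k=0}^mD_k(\sigma)^{(-1)^{k+1}},
\]
defined at those $\sigma$ where all $D_k(\sigma)$ are positive.
\end{definition}

So $R_\tau$ is defined outside a polar set. For $\Real\sigma$ large, it is the absolute value of \eqref{eq Ruelle}, with $\tr$ replaced by $\tau$. By the Riesz decomposition,
\[
D_k(0)>0\quad\Longleftrightarrow\quad\int_{|\sigma|<1}\log|\sigma|\,d\mu_k(\sigma)>-\infty .
\]
Thus $D_k(0)$ may well be positive when $0$ lies in the support of $\mu_k$.

\begin{example}
If $\cA$ is a matrix algebra, then $D_k$ is the absolute value of the usual dynamical determinant, and $\mu_k$ counts resonances. If $\cA=\cN\Z^d$, then formula \eqref{eq Dk} below shows that $\log D_k$ and $\mu_k$ are the averages of these objects over the unitary characters of $\Z^d$. The classical determinant is real-analytic in the character. So $D_k(0)>0$ as soon as zero is not a resonance in degree $k$ for one character.
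\end{example}

\subsection{The $L^2$-Fried theorem}

\begin{theorem}[$L^2$-Fried theorem]\label{thm Fried}
\leavevmode
\begin{itemize}
\item[(a)] Suppose that $D_k(0)>0$ for all $k$. Then $X$ is det-acyclic, and
\[
R_\tau(0)=T_\tau(X).
\]
\item[(b)] Suppose that $X$ is det-acyclic, and that $D_k(0)>0$ for all $k$ with at most one exception. Then $D_k(0)>0$ for all $k$.
\end{itemize}
\end{theorem}
This theorem is proved in Section \ref{sec Fried}.

\begin{remark}
The hypothesis in (a) is the $L^2$-analogue of the condition in \cite{DGRS20} that zero is not a resonance. By \cite{BL26}, it cannot be replaced by acyclicity, even for $\cA=\C$.
\end{remark}

\subsection{Hyperbolic volume}

For an orientable, irreducible three-manifold $X$, let $\Vol(X)$ be the sum of the volumes of the hyperbolic pieces in its geometric decomposition. Many hyperbolic three-manifolds carry Anosov flows; see for example \cite{Goodman83}.

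\begin{theorem}\label{thm volume}
Let $\varphi$ be any smooth Anosov flow on a compact, orientable three-manifold $X$, and let $\cA=\cN\pi_1$. Then $D_0(0)=D_2(0)=1$, and
\[
\log R_\tau(0)=\log D_1(0)=\frac{\Vol(X)}{6\pi}.
\]
The function $\log D_1$ is the only subharmonic function with Laplacian $2\pi\mu_1$ that vanishes for $\Real\sigma$ large. If $\Vol(X)>0$, then $\supp\mu_1$ separates a neighbourhood of $0$ from the half-plane where \eqref{eq series} holds.
\end{theorem}
\begin{proof}
It is classical that $X$ is irreducible, that $\pi_1$ is infinite, and that no closed flow curve is contractible \cite{Novikov65,PT72}. So the series \eqref{eq series} vanishes for all $k$. This gives the uniqueness claim, because the difference of two such functions is harmonic.

The flow preserves the $L^1$-norm of sections of $\cE_0$. The bundle $\cE_2$ is $\cE$ twisted by the orientation bundle, and the flow preserves the supremum norm of its sections. So for $k=0,2$, the integrals $B'\cR(\sigma)A'$ converge for $\Real\sigma>0$, and the zero probe is a regulariser on this half-plane. By Theorem \ref{thm cont}, $\log D_k$ is harmonic there, hence zero.

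We now use the following fact (Theorem 3.8.3 in \cite{Ransford95}). If $\Omega$ is connected and open, then the value of a subharmonic function at a point of $\overline\Omega$ is its upper limit from within $\Omega$. It follows that $D_0(0)=D_2(0)=1$.

By geometrisation and the theorem of L\"uck and Schick (\cite{LS99}; Theorem 4.3 in \cite{Luck02}), $X$ is det-acyclic and $\log T_\tau(X)=\Vol(X)/6\pi$. So both parts of Theorem \ref{thm Fried} apply, and give the value of $D_1(0)$.

Finally, let $\Omega$ be the component of $\C\setminus\supp\mu_1$ that contains the half-plane in question. Then $\log D_1=0$ on $\Omega$. If $0\in\overline\Omega$, then $\log D_1(0)=0$ by the fact above, so $\Vol(X)=0$.
\end{proof}

\subsection{The equivariant Fried conjecture}

Suppose that $X$ is oriented and odd-dimensional. Let $M\to X$ be a Galois cover with group $\Gamma$, and $F\to M$ a $\Gamma$-equivariant, flat Hermitian vector bundle of rank $r$. Take $\cA=\cN\Gamma\otimes M_r(\C)$ and $\tau=\tr_e\otimes\tr$. Let $\rho$ be the tensor product of $\pi_1\to\Gamma$ with the holonomy of $F/\Gamma$.

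Let $g\in\Gamma$ have finite conjugacy class, and let $z_g\in\C\Gamma$ be the sum of its conjugates. The $g$-trace of \cite{HS22,HS25a} is then $\tau(z_g\,\cdot\,)$. Write $z_g=\sum_jc_jz_j$, with $z_j\in\C\Gamma$ central, positive and invertible in $\cN\Gamma$. Each trace $\tau_j=\tau(z_j\,\cdot\,)$ lies between two positive multiples of $\tau$. By \eqref{eq Dk}, $\log D_k$ depends linearly on the trace. So the zero set of $D_k$ and the support of $\mu_k$ are the same for $\tau_j$ as for $\tau$. For real $\sigma$ outside these zero sets, put
\[
\log\hat R^g(\sigma)=2\sum_jc_j\log R_{\tau_j}(\sigma).
\]
By linearity, this is independent of the decomposition of $z_g$.

\begin{corollary}\label{cor HS}
For large real $\sigma$, $\hat R^g$ is the equivariant Ruelle $\zeta$-function $R^g$ of \cite{HS25b}.
\begin{itemize}
\item[(a)] If $D_k(0)>0$ for all $k$, then the Laplacian twisted by $F$ has trivial $L^2$-kernel, the torsion $T_g$ converges, and $\hat R^g(0)=T_g^2$.
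\item[(b)] If $[0,\infty)$ is disjoint from $\supp\mu_k$ for all $k$, then $R^g$ continues holomorphically to a neighbourhood of $[0,\infty)$, and \eqref{eq HS} holds.
\end{itemize}
\end{corollary}
\begin{proof}
For large real $\sigma$,
\[
\log\hat R^g(\sigma)=\sum_\gamma\frac{T^\#_\gamma}{l_\gamma}e^{-\sigma l_\gamma}\sgn\det(1-P_\gamma)\,\tau\bigl(z_g(\rho(\gamma)^{-1}+\rho(\gamma))\bigr).
\]
As $m$ is even and $\det P_\gamma>0$, the sign is unchanged if $P_\gamma$ is inverted. So the two terms are the contributions of positive and negative periods to $\log R^g$.

The logarithm of analytic torsion is linear in the trace. So (a) follows from Theorem \ref{thm Fried} and \cite{BFKM96}, applied to each $\tau_j$. In case (b), all functions $\log D_k$ are harmonic near $[0,\infty)$. Hence $\log\hat R^g$ is real-analytic there, and (a) applies.
\end{proof}

\section{Construction of the $\zeta$-function}\label{sec constr}

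\subsection{Independence of the regulariser}

\begin{lemma}\label{lem indep}
Let $(A,B)$ and $(A',B')$ be regularisers on $U$ and $U'$, with associated matrices $E$ and $E'$. Then $\dett E=e^h\dett E'$ on $U\cap U'$, with $h$ harmonic.
\end{lemma}
\begin{proof}
Let $(\tilde A,\tilde B)$ be the direct sum of the two probes, and $p$, $p'$ the projections onto the two summands. Put
\[
Y_0=\tilde B\cR\tilde A,\qquad Y=\tilde B\cR_{A,B}\tilde A,\qquad Y'=\tilde B\cR_{A',B'}\tilde A.
\]
For large real $\sigma$, we have $Y=Y_0(1+pY_0)^{-1}$ and $Y'=Y_0(1+p'Y_0)^{-1}$. It follows that $1+(p'-p)Y$ has inverse $1+(p-p')Y'$, and that
\[
1-pY=(1-p'Y')\bigl(1+(p'-p)Y\bigr).
\]
These identities extend to the connected set $U\cap U'$, where $Y$ and $Y'$ are holomorphic. The matrices $1-pY$ and $1-p'Y'$ are block triangular, with determinants $\dett E$ and $\dett E'$.
\end{proof}

\subsection{Cross-sections}

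A \emph{holonomy} is a local diffeomorphism between transversals to the flow, obtained by following flow curves.

\begin{lemma}\label{lem sections}
There are numbers $0<t_0<t_1$ and a finite union $\Sigma$ of open transversal discs $\Sigma_i$ with disjoint closures, each identified with a ball in the torus $\R^m/2\pi\Z^m$. There are also a function $\chi\in C_c^\infty(\Sigma;[0,1])$ and real quadratic forms $Q_i$ on $\R^m$, such that the following hold.
\begin{itemize}
\item[(a)] Two crossings of $\overline\Sigma$ by a flow curve are at least time $t_0$ apart. Two crossings of the same $\overline\Sigma_i$ are more than $3t_1$ apart.
\item[(b)] Every open flow segment of length $t_1$ meets the interior $\Sin$ of $\{\chi=1\}$.
\item[(c)] There is a $c_0>0$ such that every holonomy $f$ from $\Sigma_i$ to $\Sigma_j$, with flight time in $(0,t_1]$, satisfies
\[
Q_j(\eta)\ge Q_i\bigl((T_xf)^*\eta\bigr)+c_0|\eta|^2\qquad\text{for all $x$ and all $\eta\in\R^m$.}
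\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $3t_1$ be less than the least period. Choose finitely many disjoint, closed transversal discs, and compact subsets of their interiors that meet every flow segment of length $t_1/2$; see \cite{Bowen73}. For some $t_2<t_1/4$, the flow boxes over these discs for times in $[0,2t_2]$ are embedded and disjoint. Fix coordinates on each disc.

For small $r>0$, cover the compact subsets by open balls of radius $r\sqrt m$ with centres in $r\Z^m$. Enlarge these balls by a factor $4$. Enlarged balls whose centres agree modulo $10mr\Z^m$ have disjoint closures. Assign one of $(10m)^m$ equally spaced times in $[0,t_2)$ to each residue class, and flow the enlarged balls in that class for that time. The results are the $\Sigma_i$. Choose $\chi$ equal to $1$ on the small balls, and supported in their doubles.

Then (b) holds, and so does the first part of (a), with $t_0=t_2(10m)^{-m}$ \emph{independent of $r$}. The second part of (a) holds for small $r$, since otherwise a limit would give a closed flow curve of period at most $3t_1$.

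The annihilator of $u$ in $T^*X$ splits into subbundles that the flow expands and contracts. For an adapted continuous metric, put $Q(\xi)=|\xi^+|^2-|\xi^-|^2$, where $\xi^+$ is the expanded component and $\xi^-$ the contracted one. Pushing forward for a time in $[t_0,t_1]$ increases $Q(\xi)$ by at least a fixed multiple of $|\xi|^2$. We identify $T^*\Sigma_i$ with this annihilator, and let $Q_i$ be the value of $Q$ at the centre of $\Sigma_i$. The error made by freezing $Q$ tends to zero with $r$, which gives (c).
\end{proof}

Fix $\tilde\chi\in C_c^\infty(\Sigma)$ that equals $1$ on concentric balls containing $\supp\chi$ in their interiors. Fix lifts of the discs to $\tilde X$; these trivialise $\cE|_\Sigma$. A smooth \emph{$k$-current} on $\Sigma$ is a section of $\bigwedge^kT\Sigma$ twisted by densities.

For $x\in\Sigma$, let $x_n=\varphi_{s_n}(x)$, with $0<s_1<s_2<\cdots$, be the successive crossings of $\Sigma$. Put
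\[
p_n(x)=\prod_{i=1}^n(1-\chi(x_i)).
\]
Let $G(\sigma)$ be the operator that pushes an $\cE$-valued current forward from $x$ to $x_n$, with weight $e^{-\sigma s_n}p_{n-1}(x)$, and sums over $n\geq1$. The numbering of the crossings jumps at $\partial\Sigma$. But $\chi$ vanishes there, so $G$ maps compactly supported smooth currents to smooth currents. Only times $s_n\le t_1$ contribute. The \emph{transfer operator} is
\[
\cL(\sigma)=\chi G(\sigma)\tilde\chi=\sum_eY_e(\sigma)\otimes\rho(e).
\]
Here $e$ runs over a finite subset of $\pi_1$. Each $Y_e$ is a finite sum of scalar operators $w\mapsto f_*(bw)$, with $f$ a holonomy as in Lemma \ref{lem sections}(c) and $b$ smooth and compactly supported. We view $\cL$ as acting on the disjoint union of the tori.

\subsection{A Banach algebra with a flat trace}

Let $\xi$ range over the frequencies of all the tori, and write $Q(\xi)=Q_i(\xi)$ on the $i$th torus. For a large constant $b_0$, put $\lambda(\xi)=\lfloor b_0\arsinh Q(\xi)\rfloor$. For $s>0$, let $\cH$ be the Hilbert space of currents of all degrees with
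\[
\|w\|^2=\sum_\xi e^{-2s\lambda(\xi)}|\hat w(\xi)|^2<\infty.
\]
The weight and its inverse grow at most polynomially. So $\cH$ contains the smooth currents, and smooth forms define continuous functionals on it.

Call an operator \emph{triangular} if its Fourier matrix entries from $\xi$ to $\eta$ vanish whenever $\lambda(\eta)\le\lambda(\xi)$. Let $\kB$ consist of the sums $Y=Y^\uparrow+Y^1$, with $Y^\uparrow$ bounded and triangular, and $Y^1$ of trace class. With the norm $\inf(\|Y^\uparrow\|+\|Y^1\|_1)$, this is a Banach algebra. For degree-preserving $Y$, let $\Tr_kY$ be the sum of the diagonal Fourier entries in degree $k$. This is the trace of $Y^1$ in that degree. Products of triangular operators are triangular, so $\Tr_k$ is a continuous trace.

Let $S_\eps$ be convolution with a smooth probability density supported in the $\eps$-ball. By dominated convergence,
\begin{equation}\label{eq mollify}
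\Tr_kY=\lim_{\eps\to0}\Tr_k(S_\eps Y).
\end{equation}
So $\Tr_k$ is the flat trace. In particular, it is zero if the Schwartz kernel of $Y$ vanishes near the diagonal.

\begin{lemma}\label{lem split}
Let $Yw=f_*(bw)$, with $f$ as in Lemma \ref{lem sections}(c), and $b$ a smooth, compactly supported matrix function. If $b_0$ is large enough, then $Y=Y^\uparrow+Y^1$, where $Y^\uparrow$ is triangular with
\[
\|Y^\uparrow\|\le(e^s-1)^{-1}\|Y\|_{L^2},
\]
and $Y^1$ has a smooth kernel. Each seminorm of this kernel is bounded by a $C^n$-norm of $b$.
\end{lemma}
\begin{proof}
Let $Y^\uparrow$ consist of the entries with $\lambda(\eta)>\lambda(\xi)$. The entries with $\lambda(\eta)=\lambda(\xi)+n$ form an operator of norm at most $e^{-sn}\|Y\|_{L^2}$ on $\cH$. Summing over $n\ge1$ gives the bound.

The remaining entries are integrals of smooth amplitudes against $e^{i(\xi\cdot x-\eta\cdot f(x))}$, where $\lambda(\eta)\le\lambda(\xi)$. This inequality implies that
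\[
Q(\eta)\le Q(\xi)+(e^{1/b_0}-1)(1+|Q(\xi)|).
\]
Suppose that $|\xi-(T_xf)^*\eta|\le c_1(|\xi|+|\eta|)$, with $c_1$ small. Then $|\xi|$ and $|\eta|$ are comparable, and Lemma \ref{lem sections}(c) gives $Q(\eta)\ge Q(\xi)+c_0|\eta|^2/2$. For large $b_0$, the two inequalities are compatible only for bounded $\xi$ and $\eta$. Outside a bounded set, the gradient of the phase is therefore at least $c_1(|\xi|+|\eta|)$. Integration by parts shows that the entries decay rapidly.
\end{proof}

Let $\kA$ be the projective tensor product $\kB\hat\otimes\cA$. It acts on $\cH_\cA=\cH\hat\otimes\cA$. We denote its traces $\Tr_k\otimes\tau$ by $\Tr_k$ again. Logarithms of elements near $1$ are defined by power series. Since $d\Tr_k\log a=\Tr_k(a^{-1}da)$, the function $\Tr_k\log$ is additive on products of elements near $1$.

\subsection{Proof of Theorem \ref{thm cont}}\label{sec pf cont}

Fix $c>0$. By Lemma \ref{lem split}, $\cL(\sigma)$ is holomorphic with values in $\kA$. The weights $e^{-\sigma s_n}$ are bounded in every $C^n$-norm on $U_c$, and tend to zero as $\Real\sigma\to\infty$. We can therefore choose first $s$, and then a projection $\Pi$ onto finitely many Fourier modes, so that on $U_c$,
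\begin{equation}\label{eq small}
\sum_e\bigl(\|Y_e^\uparrow\|+\|Y_e^1(1-\Pi)\|_1\bigr)\le\frac1{100}.
\end{equation}
Then $a=1-\cL(1-\Pi)$ is invertible on $U_c$. Put
\[
E=1-\Pi a^{-1}\cL\Pi\qquad\text{on }(\im\Pi)\otimes\cA,
\]
and let $E_k$ be its part in degree $k$. We will show that
\begin{equation}\label{eq Dk}
D_k=\exp(\Real\Tr_k\log a)\,\dett E_k.
\end{equation}

\emph{The trace formula.} We have $1-\cL=a(1-a^{-1}\cL\Pi)$. For $\Real\sigma$ large in $U_c$, the logarithm of the right hand side of \eqref{eq Dk} is therefore $-\Real\sum_n\frac1n\Tr_k\cL^n$. By \eqref{eq mollify}, $\Tr_k\cL^n$ is a sum over fixed points of holonomies. These correspond to closed flow curves with $n$ marked crossings, one of which is the base point. A marked crossing has weight $\chi$, and any other crossing has weight $1-\chi$. The factor $1/n$ removes the choice of base point, up to the symmetry factor $T^\#_\gamma/l_\gamma$. The weights of all nonempty markings of $\gamma$ add up to $1-\prod(1-\chi)$, which is $1$ by Lemma \ref{lem sections}(b). We obtain the series \eqref{eq series}.

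\emph{The regulariser.} In the flow box $\Sigma\times(-t_0/2,t_0/2)$, a section of $\cE_k$ is a $t$-dependent current $v(t)$ on $\Sigma$. Let $\beta\in C_c^\infty(0,t_0/3)$ have integral $1$. For $w\in(\im\Pi)\otimes\cA$ of degree $k$, put
\[
(Aw)(t)=\beta(t)e^{-\sigma t}\tilde\chi w,\qquad Bv=\Pi\chi\int\beta(-t)e^{\sigma t}v(t)\,dt.
\]
We claim that $(A,B)$ is a regulariser on $U_c$, with associated matrix $E_k$.

Insert $1=\chi+(1-\chi)$ at each crossing of $\Sigma$ in the integral that defines $\cR$. For large real $\sigma$, this gives
\[
\cR=\cR_0+J\Theta I,\qquad\Theta=(1-\cL)^{-1}.
\]
Here $\cR_0$ is defined like $\cR$, with a factor $1-\chi$ at every crossing. The operator $I$ is $\chi$ times the incoming value of $\cR_0$ at $\Sigma$. The operator $J$ applies $\cR_0$ to a current $\tilde\chi w$ released just after $\Sigma$. These three operators only involve times up to $t_1$. For any probe $(A',B')$, the families $B'\cR_0A'$, $IA'$ and $B'J$ are therefore entire. The last two consist of smooth currents and smooth forms, respectively.

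By construction, $IA=\cL\Pi$, $BJ=\Pi\cL$ and $B\cR_0A=\Pi\cL\Pi$. As $a\Pi=\Pi$, we get
\[
1+B\cR A=\Pi\Theta\Pi=E^{-1}.
\]
Furthermore, modulo entire functions,
\[
B'\cR A'\equiv B'J\,\Theta\,IA',\qquad B'\cR A\equiv B'J\,\Theta\Pi,\qquad B\cR A'\equiv\Pi\Theta\,IA'.
\]
So it is enough to show that the four entries of
\[
\begin{pmatrix}\Theta-\Theta\Pi E\Pi\Theta&\Theta\Pi E\\ E\Pi\Theta&-E\end{pmatrix}
=\begin{pmatrix}1-\cL&\Pi\\ \Pi&0\end{pmatrix}^{-1}
\]
extend holomorphically to $U_c$. The inverse on the right exists on all of $U_c$, because $1-(1-\Pi)\cL(1-\Pi)$ is invertible by \eqref{eq small}. This proves the claim.

\emph{Conclusion.} By Lemma \ref{lem indep}, the right hand sides of \eqref{eq Dk} for two sets of choices differ by the exponential of a harmonic function. This function vanishes for $\Real\sigma$ large, by the trace formula, and hence on the common half-strip. So \eqref{eq Dk} defines a function on $\C$. The same argument proves (b) and uniqueness. Finally, the zero probe is a regulariser on a right half-plane on which the series \eqref{eq series} converges. So $\log D_k$ is harmonic there, and (a) holds on that whole half-plane. \qed

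\section{Proof of the $L^2$-Fried theorem}\label{sec Fried}

From now on, $\sigma=0$. We first make $1-\cL$ into a chain map. Proposition \ref{prop top} then computes the torsion of $X$ from any homotopic chain map that is unipotent up to finite rank. In Subsections \ref{sec smoothing} and \ref{sec pf Fried}, we approximate $1-\cL$ by such maps.

\subsection{A chain complex on the cross-section}

Let $\Sigma^c$ be a union of closed balls, one concentric with each $\Sigma_i$, such that $\supp\chi$ lies in the interior of $\Sigma^c$ and $\tilde\chi=1$ on $\Sigma^c$. The radii will be chosen in Subsection \ref{sec filt}. Let $V_\C$ be the space of smooth scalar currents with compact support in the interior of $\Sigma^c$. Let $V=V_\C\otimes\cA$, with boundary operator $\partial$. Put
\[
\delta=[\partial,\chi]G\tilde\chi,\qquad\partial'=\partial-\delta,\qquad j=1-\cL.
\]
By Lemma \ref{lem split}, $\delta$ lies in $\kA$. These operators are defined over $\C\pi_1$, and the identities below hold with $\C\pi_1$ in place of $\cA$.

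For $w\in V$, let $\sw(w)$ be the current on $X$, of one degree higher, obtained by sweeping $w$ forward along the flow, with weight $p_n$ between the $n$th and the $(n+1)$st crossings. It is a normal current: both it and its boundary have finite mass.

\begin{lemma}\label{lem chain}
On $V$, we have
\[
\partial'^2=0,\qquad\partial j=j\partial',\qquad\partial\sw=-j-\sw\partial'.
\]
\end{lemma}
\begin{proof}
The Leibniz rule for the products $p_n$ gives $[\partial,G]=-G[\partial,\chi]G$. In other words, $\partial G=G\partial'$. Hence
\[
\delta\partial'=[\partial,\chi]\partial G=-\partial\delta,\qquad\cL\partial'=\chi\partial G=\partial\cL-\delta.
\]
These imply the first two identities.

By Stokes' theorem, $\partial\sw(w)$ has three parts. The starting point contributes $-w$. The $n$th crossing contributes the push-forward of $(p_{n-1}-p_n)w=\chi(x_n)p_{n-1}w$, and these terms add up to $\cL w$. The rest is minus the sweep of $\partial(p_nw)$ over the segment after the $n$th crossing, summed over $n\ge0$. By the Leibniz rule again, this is $-\sw(\partial w-\delta w)$.
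\end{proof}

For a chain map $j'\colon(V,\partial')\to(V,\partial)$, let $\cone(j')=V\oplus V[1]$, with differential
\[
d(v_0,v_1)=(\partial v_0+j'v_1,-\partial'v_1).
\]
If $j'=j+\partial H+H\partial'$, then
\begin{equation}\label{eq unipotent}
(v_0,v_1)\mapsto(v_0+Hv_1,v_1)
\end{equation}
is an isomorphism from $\cone(j')$ to $\cone(j)$.

Let $a$ be a degree-preserving automorphism of $V$, and $W\subset V_\C$ a finite-dimensional subcomplex. Suppose that $K=a-j'$ takes values in $W_\cA=W\otimes\cA$. Then so does
\[
Z=K\partial'-\partial K=a\partial'-\partial a.
\]
Hence $W_\cA\oplus a^{-1}W_\cA$ is a subcomplex of $\cone(j')$, which we denote by $C(j',a,W)$. In the coordinates $(x,y)\mapsto(x,a^{-1}y)$, its differential is
\begin{equation}\label{eq finite d}
d(x,y)=(\partial x+y-Ka^{-1}y,\ -\partial y-Za^{-1}y).
\end{equation}
We use the same basis of $W$ for $x$ and $y$. Torsions then do not depend on this basis.

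\begin{lemma}\label{lem retract}
Let $\varpi\colon V_\C\to W$ be a degree-preserving projection. Writing $v=a^{-1}(1-\varpi)v_0$, the formula
\[
r(v_0,v_1)=\bigl(\varpi v_0+Kv,\ (K+\varpi j')v_1+Zv+(\varpi\partial-\partial\varpi)v_0\bigr)
\]
defines a chain retraction of $\cone(j')$ onto $C(j',a,W)$, in the coordinates $(x,y)$.
\end{lemma}
\begin{proof}
Put $\vartheta(v_0,v_1)=(0,v)$. Expanding $1-d\vartheta-\vartheta d$, and applying $a$ to the second component, gives the formula for $r$. So $r$ is a chain map into $C(j',a,W)$. It is the identity on this subcomplex, because $\vartheta$ vanishes there.
\end{proof}

\subsection{A filtration of $X$}\label{sec filt}

For $x,y\in\overline\Sigma$, write $x\to y$ if $y=\varphi_t(x)$ for some $t>0$, and $\varphi_s(x)\notin\Sin$ for $0<s\le t$. This is a closed relation. By Lemma \ref{lem sections}, it has no chains of length greater than $t_1/t_0$. By compactness, the same is true of a small open neighbourhood of this relation. Let $\nu_0(x)$ be the greatest length of a chain starting at $x$ for the enlarged relation. Mollifying $1+2\nu_0$ at a small scale, we get a smooth function $\nu\ge1$ on $\overline\Sigma$ such that
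\begin{equation}\label{eq height}
x\to y\quad\Longrightarrow\quad\nu(y)\le\nu(x)-2.
\end{equation}
Fix an integer $q>1+\max\nu$, and numbers $c_{p,i}$ with $|c_{p,i}-p|<1/4$. Define
\[
O_p=\bigcup_i\{x\in\Sigma^c\cap\Sigma_i;\ \nu(x)\le c_{p,i}\}.
\]
Then $\emptyset=O_0\subset\dots\subset O_q=\Sigma^c$. Let $V^p\subset V$ consist of the currents supported in the interior of $O_p$. By \eqref{eq height}, we have $\delta V^p\subset V^{p-1}$.

For $x\in\Sigma^c$, let $t^c(x)\le t^{\mathrm{in}}(x)$ be the first positive times at which the flow curve through $x$ meets $\Sigma^c$ and $\Sin$, respectively. Define
\[
N_p=\Sigma^c\cup\{\varphi_t(x);\ x\in O_p,\ 0<t<t^c(x)\}.
\]
Then $\Sigma^c=N_0\subset\dots\subset N_q=X$. By \eqref{eq height},
\begin{equation}\label{eq lower}
x\in O_p,\quad t^c(x)\le t\le t^{\mathrm{in}}(x)\quad\Longrightarrow\quad\varphi_t(x)\in N_{p-1}.
\end{equation}

\begin{lemma}\label{lem filt}
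For generic choices of the radii of $\Sigma^c$ and the numbers $c_{p,i}$, the following hold.
\begin{itemize}
\item[(a)] The sets $O_p$ and $N_p$ are subcomplexes of a triangulation of $X$. They are locally polyhedra in smooth charts.
\item[(b)] There is a smooth map $\Xi\colon[0,1]\times\Sigma^c\to X$, running along flow curves, that induces isomorphisms
\[
H_*(O_p,O_{p-1};\Z)\cong H_{*+1}(N_p,N_{p-1};\Z).
\]
The cover $\tilde X$ is trivialised over $N_p\setminus N_{p-1}$ by lifting these flow curves.
\item[(c)] For $w\in V^p$, the current $\sw(w)$ is supported in $N_p$. It differs from $\Xi_*([0,1]\times w)$ by a current supported in $N_{p-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $x_n\in O_p$ converges to $x$, and that $s_n\in(0,t^c(x_n))$ converges to $t$. The flow curve through $x$ cannot cross the interior of $\Sigma^c$ at a time in $(0,t)$. So either $t<t^c(x)$, or $\varphi_t(x)\in N_{p-1}$ by \eqref{eq lower}. This shows that $N_p$ is closed. It also shows that the flow defines a homeomorphism
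\begin{equation}\label{eq layer}
\{(t,x);\ x\in O_p\setminus O_{p-1},\ 0<t<t^c(x)\}\cong N_p\setminus N_{p-1}.
\end{equation}

(a) By Lemma \ref{lem sections}(a), the flow box over $\Sigma_i$ for times in $(-t_0/2,2t_1)$ is embedded. On it we have the time function $\theta_i$, and the flow-invariant extensions of $\nu$ and of the radial function. Choose the levels $c_{p,i}$, the radii, and numbers $T_i\in(t_1,2t_1)$ generically. We apply Sard's theorem to every collection of these functions, on $X$ and on each $\Sigma_j$. It follows that the corresponding level hypersurfaces and the discs $\Sigma_j$ have normal crossings.

The compact boxes $\{\varphi_t(x);\ x\in O_p\cap\Sigma_i,\ 0\le t\le T_i\}$ are thus manifolds with corners in general position. Their faces generate a Whitney stratification of $X$, in which strata are locally unions of coordinate orthants. Distinct functions $\theta_i$ differ by at least $t_0$ wherever both are defined. So along a connected stratum outside $\Sigma^c$, the disc of $\Sigma^c$ that was crossed last is constant. So is the answer to whether this crossing lies in $O_p$. Hence $O_p$ and $N_p$ are unions of connected strata. Now apply Goresky's triangulation theorem \cite{Goresky78}.

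(b) There is a smooth function $t$ on $\Sigma^c$ with $t^c\le t\le t^{\mathrm{in}}$. Indeed, near a point $x_0$, take the first time at which its flow curve meets the interior of $\Sigma^c$, and continue this crossing time smoothly. It satisfies both inequalities near $x_0$, because the closure of $\Sin$ lies in the interior of $\Sigma^c$. Then use a partition of unity.

Put $\Xi(s,x)=\varphi_{st(x)}(x)$. By \eqref{eq lower}, this is a map of pairs from $([0,1],\{0,1\})\times(O_p,O_{p-1})$ to $(N_p,N_{p-1})$. By \eqref{eq layer}, the preimage of $N_p\setminus N_{p-1}$ is mapped homeomorphically. This preimage is open in $(0,1)\times(O_p\setminus O_{p-1})$, and meets each fibre in a nonempty interval. By proper base change, its inclusion induces an isomorphism on integral cohomology with compact supports. So $\Xi$ induces an isomorphism on relative cohomology, and hence on relative homology. The claim about $\tilde X$ follows from \eqref{eq layer}.

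(c) The two currents agree up to time $t^c$, and vanish after time $t^{\mathrm{in}}$. Now use \eqref{eq lower}.
\end{proof}

\subsection{Chain maps that are unipotent up to finite rank}

\begin{proposition}\label{prop top}
Let $j'=j+\partial H+H\partial'=a'-K'$, where $H$, $a'$ and $K'$ are operators on $V$ defined over $\C\pi_1$. Suppose that $(1-a')V^p\subset V^{p-1}$ for all $p$, and that $K'$ has finite rank. Then every finite-dimensional subspace of $V_\C$ lies in a finite-dimensional subcomplex $W^+$ with the following property. The complex $C(j',a',W^+)$ is defined, and there is a homotopy equivalence
\[
C(j',a',W^+)\to C(X;\cE)
\]
whose cone has torsion $1$.
\end{proposition}
\begin{proof}
We work over $\C\pi_1$, that is, with compactly supported currents on $\tilde X$, and tensor with $\cA$ at the end.

The homology of $V^p_\C$ is $H_*(O_p;\C)$, which is finite-dimensional. Split each $V^p_\C/V_\C^{p-1}$ into its homology and a contractible complex, and apply the homological perturbation lemma. This writes $V_\C$, as a filtered complex, as a direct sum of two parts. One is finite-dimensional. The other has a filtration-preserving contraction $k$, with $k^2=0$.

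Let $W^+$ be the smallest graded subspace that is stable under $\partial$ and $k$, and contains the finite-dimensional part, the given subspace, and the ranges of the scalar components of $K'$. It is finite-dimensional, and $W^+\cap V^p_\C\to V^p_\C$ is a quasi-isomorphism for all $p$.

Filter $C^+=C(j',a',W^+)$ by the subcomplexes in which $x$ is arbitrary and $y\in V^p$. Both $1-a'$ and $\delta$ lower the filtration of $V$. Omitting the factor $\C\pi_1$, the graded pieces are therefore
\[
\gr^0C^+=W^+,\qquad\gr^pC^+=(\gr^pW^+)[1]\quad(p\ge1),
\]
with differentials induced by $\partial$.

By Lemma \ref{lem chain} and \eqref{eq unipotent},
\[
\Psi(v_0,v_1)=v_0+Hv_1-\sw(v_1)
\]
is a chain map from $C^+$ to normal currents. By Lemma \ref{lem filt}(c), it maps the $p$th level to currents supported over $N_p$. The sets $N_p$ and $O_p$ are Lipschitz neighbourhood retracts, so normal currents compute their homology \cite{FF60}. As the graded pieces of $C^+$ are free, $\Psi$ lifts, up to filtered homotopy, to a filtered chain map into the cellular complex of $\tilde X$.

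We compute the torsion of its cone, one graded piece at a time. By Lemma \ref{lem filt}(b), all the pieces are obtained from complexes of vector spaces by tensoring with $\C\pi_1$. Chain maps between such complexes are determined up to homotopy by their action on homology.

Let $\omega_p>0$ be the torsion of the cone of the equivalence
\[
\gr^pW^+\to C(O_p,O_{p-1};\C),
\]
tensored with $\cA$. On level $0$, our map is the natural equivalence $W^+\to C(\Sigma^c;\C)$. By (T2), its cone has torsion $\prod_p\omega_p$. On level $p\ge1$, Lemma \ref{lem filt} shows that our map is, up to sign, the composition
\[
(\gr^pW^+)[1]\to C(O_p,O_{p-1};\C)[1]\xrightarrow{\ \Xi_*\ }C(N_p,N_{p-1};\C).
\]
The second map is a homotopy equivalence over $\Z$, so its cone has torsion $1$. Because of the shift in degree, level $p$ contributes $\omega_p^{-1}$.

Our map is thus an equivalence on each graded piece, and the product of all contributions is $1$.
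\end{proof}

\subsection{Smoothing the transfer operator}\label{sec smoothing}

\begin{lemma}\label{lem smoothing}
For each small $\eps>0$, there are scalar operators $S$ and $\kappa$ on the tori, with $1-S=\partial\kappa+\kappa\partial$, such that the following hold.
\begin{itemize}
\item[(a)] $S$ has finite rank. Both operators preserve smoothness, and move supports by $O(\eps)$.
\item[(b)] $S-S_\eps^2$ has trace norm $O(\eps)$ on $\cH$.
\item[(c)] $\kappa$ is the sum of a Fourier multiplier of norm $O(\eps)$ and an operator of trace norm $O(\eps)$ on $\cH$.
\end{itemize}
\end{lemma}
\begin{proof}
Averaging straight-line homotopies gives $1-S_\eps=\partial\kappa_\eps+\kappa_\eps\partial$. Here $\kappa_\eps$ is a Fourier multiplier of norm $O(\eps)$, which moves supports by at most $\eps$.

We orient the tori, identify currents with forms, and use Whitney's approximation on a cubical grid of mesh $\eta\le\eps$. In one variable, let $P_1$ be linear interpolation on functions, and averaging over grid intervals on one-forms. For a one-form $\alpha$, put
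\[
k_1\alpha(x)=\int_{x_0}^x(\alpha-P_1\alpha),
\]
where $x_0$ is the grid point preceding $x$. Then $1-P_1=dk_1+k_1d$. In $m$ variables, put
\[
P=P_1^{\otimes m},\qquad k=\sum_{n=1}^mP_1^{\otimes(n-1)}\otimes k_1\otimes1^{\otimes(m-n)},
\]
with graded tensor products. After adjusting the sign of $k$ in each degree, we have $1-P=\partial k+k\partial$. The operator $P$ has finite rank. Both $k$ and $1-P$ move supports by $O(\eta)$, and have norm $O(\eta)$ from $C^1$ to $L^\infty$.

For fixed $\eps$, the kernels of $S_\eps kS_\eps$ and $S_\eps(1-P)S_\eps$ therefore tend to zero in $C^\infty$ as $\eta\to0$. Choose $\eta$ so that these operators have trace norm at most $\eps$. Now take
\[
S=S_\eps PS_\eps,\qquad\kappa=(1+S_\eps)\kappa_\eps+S_\eps kS_\eps.\qedhere
\]
\end{proof}

Put $H_\eps=\kappa\cL$ and $j_\eps=j+\partial H_\eps+H_\eps\partial'$. For small $\eps$, these operators preserve $V$. Since $\cL\partial'=\partial\cL-\delta$, we find that
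\begin{equation}\label{eq jeps}
j_\eps=a'_\eps-S\cL,\qquad\text{where }a'_\eps=1-\kappa\delta.
\end{equation}
By \eqref{eq height}, the operator $\kappa\delta$ lowers the value of $\nu$ on supports by at least $7/4$, for small $\eps$. This has two consequences. First, $\kappa\delta V^p\subset V^{p-1}$, so Proposition \ref{prop top} applies to \eqref{eq jeps}. Second, the kernels of all powers of $\kappa\delta$ vanish near the diagonal. As $\kappa\delta\to0$ in $\kA$, we conclude from \eqref{eq mollify} that
\begin{equation}\label{eq trace zero}
\Tr_k\log a'_\eps=0\qquad\text{for all }k.
\end{equation}

\subsection{Proof of Theorem \ref{thm Fried}}\label{sec pf Fried}

Let $s$ and $\Pi$ be as in \eqref{eq small}, at $\sigma=0$. Put $K=\cL\Pi$. Let $W\subset V_\C$ be a finite-dimensional subcomplex such that $K$ takes values in $W_\cA$. Neither $K$ nor $W$ depends on $\eps$. With $j_0=j$ and $H_0=0$, define
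\[
a_\eps=j_\eps+K,\qquad h_\eps=\sum_k(-1)^{k+1}\Real\Tr_k\log a_\eps\qquad(\eps\ge0).
\]
Then $a_0$ is the operator $a$ in \eqref{eq Dk}.

\emph{Step 1: convergence.} By Lemma \ref{lem smoothing},
\[
1-a_\eps=(S_\eps^2-1)\cL+\cL(1-\Pi)+o(1)\qquad\text{in }\kA.
\]
The multipliers $S_\eps^2$ have norm at most $1$, and tend to $1$ strongly. So the triangular parts of the scalar components of $1-a_\eps$ converge strongly, and their trace-class parts converge in trace norm. By \eqref{eq small}, $1-a_\eps$ has norm less than $1/10$ in $\kA$, for small $\eps$.

It follows that $a_\eps^{-1}\to a_0^{-1}$ strongly on $\cH_\cA$, with bounded norms. It also follows that $\Tr_k(1-a_\eps)^n$ converges for every $n$. Indeed, a product of triangular operators has trace zero, and any other product can be cyclically permuted to end in a trace-class factor. By dominated convergence,
\begin{equation}\label{eq h conv}
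h_\eps\to h_0.
\end{equation}

\emph{Step 2: the torsion for $\eps>0$.} Let $W^+\supset W$ be given by Proposition \ref{prop top}, applied to \eqref{eq jeps}. The difference $a'_\eps-a_\eps=S\cL-K$ maps $\cH_\cA$ into $W^+_\cA$. The operator $a'_\eps$ is bijective on $V$ and injective on $\cH_\cA$. Hence $a_\eps^{-1}$ preserves $V$, and we may form
\[
C_\eps=C(j_\eps,a_\eps,W)\subset C(j_\eps,a_\eps,W^+).
\]
By \eqref{eq finite d}, the quotient is the cone of the identity map of $W^+_\cA/W_\cA$. It is contractible, with torsion $1$.

The complexes $C(j_\eps,a_\eps,W^+)$ and $C(j_\eps,a'_\eps,W^+)$ are the same subcomplex of $\cone(j_\eps)$. Their coordinates $y$ are related by $a'_\eps a_\eps^{-1}$. This operator is close to $1$ in $\kA$, and differs from $1$ by an operator with values in $W_\cA^+$. So $\Tr_k$ of its logarithm is the trace of the logarithm of its restriction to $W^+_\cA$. By \eqref{eq trace zero}, this restriction has determinant $\exp(-\Real\Tr_k\log a_\eps)$ in degree $k$.

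We now combine (T3) with Proposition \ref{prop top}. We find that $C_\eps$ is det-acyclic if and only if $X$ is, and that in this case
\begin{equation}\label{eq torsion eps}
T_\tau(X)=e^{h_\eps}\,T(C_\eps).
\end{equation}

\emph{Step 3: the limit complex.} The operators $K$ and $Z=K\partial'-\partial K$ are independent of $\eps$, and extend continuously to $\cH_\cA$. By Step 1, the differentials \eqref{eq finite d} of $C_\eps$ converge in norm, as matrices over $\cA$. The limit is a complex $C_0$, given by \eqref{eq finite d} with $a=a_0$.

Torsion is not continuous, so we need more than this convergence. We claim that for small $\eps$ there is a chain isomorphism $I_\eps\colon C_0\to C_\eps$, and that $I_\eps\to1$.

In Lemma \ref{lem retract}, choose $\varpi$ to be given by pairing with smooth forms. Then $\varpi$ and $\varpi\partial$ are continuous on $\cH$. The resulting retractions $r_\eps$ extend to $\cH_\cA\oplus\cH_\cA$. They are uniformly bounded, and converge strongly as $\eps\to0$. For $\eps,\eps'>0$, the isomorphisms \eqref{eq unipotent} give a chain map
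\[
I_{\eps,\eps'}\colon C_{\eps'}\to C_\eps,\qquad I_{\eps,\eps'}(x,y)=r_\eps\bigl(x+(H_{\eps'}-H_\eps)a_{\eps'}^{-1}y,\ a_{\eps'}^{-1}y\bigr).
\]
We have $\|H_\eps\|\to0$. So this matrix converges as $\eps'\to0$, to a chain map $I_\eps\colon C_0\to C_\eps$. For the same reasons, $I_\eps$ and $I_{\eps,\eps}=1$ have the same limit as $\eps\to0$. This proves the claim.

By (T3), $C_0$ is det-acyclic if and only if $C_\eps$ is. In that case $T(C_\eps)\to T(C_0)$, because $\dett$ is continuous on invertible matrices. Together with \eqref{eq h conv} and \eqref{eq torsion eps}, this shows that $C_0$ is det-acyclic if and only if $X$ is, and that then
\begin{equation}\label{eq torsion zero}
T_\tau(X)=e^{h_0}\,T(C_0).
\end{equation}

\emph{Step 4: conclusion.} Filter $C_0$ by the subcomplexes in which $x$ and $y$ are currents of degree at most $k$. By \eqref{eq finite d}, the $k$th graded piece has a single differential, from degree $k+1$ to degree $k$. This is the restriction of $1-\cL\Pi a_0^{-1}$ to the degree $k$ part of $W_\cA$. Since $\dett(1-ab)=\dett(1-ba)$, its determinant is $\dett E_k(0)$. By (T1) and \eqref{eq Dk}, this piece is det-acyclic if and only if $D_k(0)>0$.

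If this holds for all $k$, then $C_0$ is det-acyclic by (T2), and hence so is $X$. By \eqref{eq torsion zero} and \eqref{eq Dk},
\[
T_\tau(X)=\prod_k\Bigl(e^{\Real\Tr_k\log a_0}\dett E_k(0)\Bigr)^{(-1)^{k+1}}=R_\tau(0).
\]
This proves (a). In case (b), the complex $C_0$ and all but one of its graded pieces are det-acyclic. By (T2), so is the remaining piece. \qed

\end{document}
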